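# Noisy traveling waves: coalescence times beyond the leading order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a population of $N$ branching Brownian individuals in which selection removes the least fit, we prove that the mean coalescence time of $p$ individuals in the steady state is $(t_p/2\pi^2)[\ln^3N+9\ln^2N\ln\ln N+O(\ln^2N\ln\ln\ln N)]$, where $t_p$ is the corresponding time in the Bolthausen-Sznitman coalescent. This gives the exponent $\alpha=3$ predicted by Brunet, Derrida, Mueller and Munier together with its first finite-size correction. We also obtain the Laplace transforms of the coalescence times up to $O(1/\ln N)$, and the velocity up to $O(1/\ln^4N)$.

---

The fitness of a large asexual population under selection advances as a front of the F-KPP type [1], and the finite size $N$ of the population acts on this front as a noise. The deterministic limit is approached only logarithmically. The velocity is lowered by an amount of order $\ln^{-2}N$, as predicted in [2] and proved in [3,4]. A phenomenological theory [5] refines this picture by giving the front an effective length $\ln N+3\ln\ln N$.

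Brunet, Derrida, Mueller and Munier [6] predicted that coalescence times in such populations grow like $\ln^\alpha N$ with $\alpha=3$, with the ratios of the Bolthausen-Sznitman coalescent [7]. A heuristic prefactor followed in [8]. The simulations of [6] gave $2\le\alpha\le3$, and the difference was attributed to finite-size corrections. Berestycki, Berestycki and Schweinsberg [9] proved convergence to this coalescent when selection is replaced by an absorbing wall. For a population of fixed size, Maillard [10] found the fluctuations of the front on the time scale $\ln^3N$, by a coupling which does not preserve the trees, and Berestycki and Tough [11] found its limiting shape. The limit theorem of [9] concerns the leading order, at which $\ln^3N$ and $(\ln N+3\ln\ln N)^3$ cannot be told apart.

This letter determines the coalescence times to the next order, for a population of fixed size in its steady state.

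In the **$N$-BBM**, each of $N$ individuals has a position $x_i$ which performs a Brownian motion with generator $\partial_x^2$. Each individual produces a copy of itself at rate 1, and at that moment the leftmost individual, whose position we call $m$, is removed. This is the continuous-time version of model A of [6]. Seen from $m$, the process has a unique steady state, and it has a velocity $v_N=\lim m_t/t$ [11]. We write $T_p$ for the time back to the most recent common ancestor of $p$ distinct individuals sampled uniformly in the steady state, and $\langle\cdot\rangle$ for expectations.

Let $u_*$ be the solution of $u''-2u'+u(1-u)=0$ which increases from 0 to 1, translated so that $u_*(y)=(\varphi-y+o(1))e^y$ as $y\to-\infty$. This defines a number $\varphi$. With $\gamma_E$ Euler's constant, let $L$ be the large root of the first equation in
$$L=\ln N+3\ln L+\varphi+\gamma_E-\ln(2\pi^2),\qquad T=\frac{L^3}{2\pi^2}.\tag{1}$$
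We shall prove that, for every fixed $p\ge2$ and $\lambda>0$,
$$\langle e^{-\lambda T_p/T}\rangle=\int_0^\infty\lambda e^{-\lambda t}\prod_{i=1}^{p-1}\Big(1-\frac{e^{-t}}i\Big)dt+O\Big(\frac1L\Big),\tag{2}$$
$$\langle T_p\rangle=t_pT+O(L^2\ln\ln L),\qquad t_p=\int_0^\infty\Big[1-\prod_{i=1}^{p-1}\Big(1-\frac{e^{-t}}i\Big)\Big]dt,\tag{3}$$
$$v_N=2-\frac{\pi^2}{L^2}+O(L^{-4}).\tag{4}$$
The product in Eq. (2) is the distribution function of $T_p$ in the Bolthausen-Sznitman coalescent [8]. It gives $t_2=1$, $t_3=5/4$ and $t_4=25/18$. In terms of $N$, Eq. (3) reads
$$\langle T_p\rangle=\frac{t_p}{2\pi^2}\Big[\ln^3N+9\ln^2N\,\ln\ln N+O(\ln^2N\,\ln\ln\ln N)\Big].\tag{5}$$

The proof uses products of traveling waves, which are martingales in absence of selection [12]. Waves slower than the minimal velocity are usually cut at their first zero, to describe an absorbing wall [13]. Here we keep their oscillating tails, so that selection enters through one explicit term. We then compare waves of lengths $L$ and $L+1$ to cancel the terms linear in the fluctuations, and we show that the quadratic terms have mean $O(1/L)$. We also borrow the sine-weighted sums of [9] and the crossing argument of Kolmogorov, Petrovsky and Piscounov [1], a version of which is used in [11].

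Throughout, $\omega=\pi/L$ and $\rho=1/T$, so that $Ne^{-L}=e^{-\varphi-\gamma_E}\rho$. Positive constants $C$ and $\kappa$ may change from line to line, and they depend neither on $N$ nor on the initial state. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. A probability is *overwhelming* if it is $1-O(N^{-K})$ for every $K$.

At time 0 the population is divided in an arbitrary way into *families* $A$, which are inherited at birth. We set $n_A=|A|/N$. The variable $\chi_A$ is 1 if the leftmost individual belongs to $A$, and 0 otherwise.

---

We begin with the region behind the tip, where the front is almost deterministic. Let $h_t(x)$ be the fraction of individuals at positions $\ge x$. Start from any configuration at time $-L^2$. We claim that, with overwhelming probability, for all $0\le t'\le t\le L^{10}$,
$$h_t(m_t+x)\gtrsim(1+x)e^{-x}\qquad(0\le x\le L/50),\tag{6}$$
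$$m_t-m_{t'}\ge(2-C/L^2)(t-t')-L^{-10}.\tag{7}$$

To prove this, we work in the frame moving at velocity 2. Let $\delta=N^{-1/50}$, and let $\psi$ be smooth and nondecreasing, equal to 0 below $-1$ and to 1 above 0. The smoothed front $\tilde h(t,x)=N^{-1}\sum_i\psi((x_i-x)/\delta)$ satisfies
$$d\tilde h=\big[\tilde h''+2\tilde h'+\tilde h-\psi((m-x)/\delta)\big]dt+dM.$$
The martingale $\partial_x^jM$ has jumps $O(\delta^{-j}/N)$ and variance rate $O(\delta^{-2j-2}/N)$. Burkholder's inequality with high moments, followed by Sobolev's inequality on unit intervals, gives $|M|+|M'|+|M''|\le N^{-2/5}$ with overwhelming probability. This holds at all the times considered and for all $x$ within $L^{12}$ of an initial position. That range suffices, because with overwhelming probability no lineage travels farther than $L^{11}$.

The function $\tilde h-M$ is bounded and solves a heat equation with constant drift and bounded source. Its gradient is therefore bounded after unit time. Since $\tilde h=1$ for $x\le m$, we get $\tilde h-M\ge1-C_0\delta$ wherever the sink $\psi((m-x)/\delta)$ is nonzero.

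Let $R=L/10$ and $t_*=R^2/16$. Fix $t$, and put the origin of space at $m_t-\delta$ and the origin of time at $t-t_*$. For $|x|\le R$, the function $H=e^x(\tilde h-M)$ obeys
$$\partial_sH=H''-e^x\psi((m-x)/\delta)+O(N^{-2/7}),\qquad H=e^x\tilde h+O(N^{-2/7}).\tag{8}$$
We compare it with the following solution of the heat equation:
$$U(s,x)=\operatorname{erfc}\frac{x}{2\sqrt s}+2x\Big(\frac{t_*}s\Big)^{3/2}e^{-x^2/4s}-\Big(1-\frac1{\sqrt{\pi t_*}}\Big)x.$$
For $s\le t_*$ one has $U(s,0)=1$ and $U(s,R)<0$, and $U(0,x)<0$ for $x>0$. Moreover $U(t_*,\delta)=1+\delta+O(\delta^3)$ and $U(t_*,x)\ge1+x-x^3/2t_*$. With $\epsilon_s=N^{-1/4}(1+s)$, we show that
$$H(t_*,x)\ge(1-C_0\delta)U(t_*,x)-\epsilon_{t_*}\qquad(\delta<x<R).\tag{9}$$

The function $H-U-\epsilon_s$ is a subsolution of the heat equation. It is positive at $(t_*,\delta)$ and negative on $x=0$. Along an auxiliary Brownian path run backward in time, it is a submartingale bounded from above. Hence some continuous backward path joins $(t_*,\delta)$ to $\{x=R\}$ or to $\{s=0,\,x>0\}$, with $H>U+\epsilon_s$ all along it.

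Suppose that Eq. (9) fails at some $x$. Where $H-(1-C_0\delta)U+\epsilon_s$ is negative and $U<e^x$, the sink vanishes, so this function is a supersolution there. It is positive on $s=0$ and on $x=R$. The same argument gives a backward path from $(t_*,x)$ along which it stays negative until the path meets the set $\{U\ge e^x\}$, which contains the line $x=0$. Continue this path to $(0,0)$ at constant $x/\sqrt s$. Then $U-e^x$ does not decrease, so $H<U+\epsilon_s$ on the whole of the second path. The two paths must cross, which is impossible. This proves Eq. (9), and Eq. (6) follows.

For Eq. (7), let $\nu^2=\pi^2/2t_*$ and $\mu=\sqrt{1-\nu^2}$. Define $\Omega(x)=1$ for $x\le0$, and $\Omega(x)=e^{-\mu x}(\cos\nu x+\frac\mu\nu\sin\nu x)$ from 0 up to its first zero. On the latter interval $(e^x\Omega)''\le-\nu\sin\nu x$, so that
$$e^x\Omega\le1+\nu^{-1}\sin\nu x\le1+x-x^3/2t_*.$$
For $s\ge t_*$, the function $(1-C_0\delta)e^x\Omega\big(x+2(1-\mu)(s-t_*)\big)-\epsilon_s-e^{-R}$ is a subsolution of Eq. (8) without its sink. It lies below $H$ at time $t_*$, by Eq. (9). It also lies below $H$ on the support of the sink, at $x=-R$ and at the zero of $\Omega$. By the maximum principle it stays below $H$ for a further time $L^2$. Since $1-\mu\lesssim L^{-2}$, at most $C\delta N$ individuals lie below $m_t-Cs/L^2-2\delta$ at time $t+s$, for $0\le s\le L^2$.

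Now cut time into intervals of length $\sqrt\delta$. With overwhelming probability, in each interval no lineage moves by more than $\delta^{1/5}$, and the removals outnumber the $C\delta N$ lowest individuals together with their progeny. A descendant of a higher individual is therefore the leftmost one at some moment. Thus $m_{t+s}\ge m_t-Cs/L^2-C\delta^{1/5}$ for $s\le L^2$, and iteration gives Eq. (7).

Let $\sigma$ be the first time $t$ at which Eq. (6) or Eq. (7) fails, or $L^{10}$ if that is earlier. From now on, unwanted events count only if they occur before $\sigma$, and error terms involving later times are set to zero. With this convention, the bounds below hold conditionally on the past at any stopping time, whatever the families are.

---

We next construct the waves. For $L/2\le\ell\le2L$, let $\omega_\ell=\pi/\ell$ and $c_\ell=2\sqrt{1-\omega_\ell^2}$, and write $c=c_L$. The equation $u''-c_\ell u'+u(1-u)=0$ has a saddle at $u=1$. Let $u_\ell$ be the branch of its stable manifold with $u<1$, and let $q_\ell=1-u_\ell$. This branch depends smoothly on the velocity. Suitably translated, it is within $O(\ell^{-2})$ of $u_*$ on bounded intervals, and $u_\ell'\asymp q_\ell$ for $y\ge0$.

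For $y\le0$, put $u_\ell=e^{c_\ell y/2}w$, so that $w''+\omega_\ell^2w=e^{c_\ell y/2}w^2$. The integral form of this equation has a kernel bounded by $|y-y'|$. A bootstrap from a large negative $y$ gives $|w|\lesssim1+|y|$, and Gronwall's lemma then gives $|w-e^{-y}u_*|\lesssim\ell^{-2}(1+|y|)^3$. The same integral form shows that, up to $O(e^{y/2})$, $w$ is a combination of $\cos\omega_\ell y$ and $-\omega_\ell^{-1}\sin\omega_\ell y$, with coefficients $\varphi+O(\ell^{-2})$ and $1+O(\ell^{-2})$. After a last translation,
$$u_\ell(y)=e^{c_\ell y/2}\Big[\frac{\sin\omega_\ell(\varphi_\ell-y)}{\omega_\ell}+O(e^{y/2})\Big],\qquad\varphi_\ell=\varphi+O(\ell^{-2}),\tag{10}$$
and this expansion may be differentiated.

Define an increasing envelope $\bar u_\ell(y)$, equal to 1 for $y\ge0$, to $e^y[1+\min(-y,y+\ell)]$ on $[-\ell,0]$, and to $e^{(y-\ell)/2}$ below $-\ell$. The preceding facts give
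$$|u_\ell|\lesssim\bar u_\ell,\qquad|u_\ell^{(j)}|\lesssim\bar u_\ell\,q_\ell\ \ (j\ge1),\qquad u_\ell,\ \frac{u_\ell'}{q_\ell}\gtrsim\bar u_\ell\ \ (y\ge C-\ell).\tag{11}$$

We locate the tip of the front as follows. Let $\zeta(d)=e^{-d}\omega^{-1}\sin\omega d$ for $d\le L$, and $\zeta(d)=0$ beyond. This function is nonincreasing for $d\ge1$. Let $b$ be the smallest $\beta\ge1+\max x_i$ for which $\sum_i\zeta(\beta-x_i)\le1$. In terms of the depths $d_i=b-x_i$, set
$$z_A=\sum_{i\in A}\zeta(d_i),\qquad Y_A=\sum_{i\in A}e^{-d_i},\qquad Y=\sum_AY_A,\qquad W=\frac{Ne^{m-b}}\rho.\tag{12}$$
The sum $\sum_Az_A$ lies in $[1/3,1]$, and it equals 1 when $Y<1/e$.

Let $S(s)=\sum_i\bar u_L(x_i-s)$. For $\beta\ge1+\max x_i$ one has $\sum_i\zeta(\beta-x_i)\le S(\beta)\lesssim\sum_i\zeta(\beta-x_i)+\rho$. In every configuration, therefore,
$$1/L\lesssim Y\lesssim1,\qquad S(b)\asymp1,\qquad S(b+r)\lesssim e^{-r/2}\quad(r\ge0).\tag{13}$$
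When Eq. (6) holds, we also have, for $0\le r\le L/4$,
$$S(m+L-r)\ge N\int_0^{L/50}\bar u_L'(x-L+r)\,h(m+x)\,dx\gtrsim Ne^{r-L}L^3\gtrsim e^r.\tag{14}$$
In particular $b\ge m+L-C$, which means that $W\lesssim1$.

Consider $\Phi_s=\prod_iq_i(x_i-s)$, where each $q_i$ is $q_L$ or $q_{L+1}$ and is inherited at birth. Integrating $u'/q$ with the help of Eq. (11) gives
$$\Phi_s\lesssim\Phi_{s'}\exp\Big(-\kappa\int_s^{s'}S\Big)\qquad(s<s'\le\infty),\tag{15}$$
because the range $y<C-L$ contributes only $O(Ne^{-L})$ to the exponent. The same bound holds for $\Phi_s^\circ$, the product without the leftmost individual.

Let $\mathcal L$ be the generator of the $N$-BBM, and let the index $m$ refer to the leftmost individual. Then $\mathcal L\Phi_s=\Phi_s\sum_i(q_i''/q_i+q_i/q_m-1)$. A wave of velocity $c_i$ satisfies $q_i''/q_i+q_i-1=c_iq_i'/q_i$, so that exactly
$$\mathcal L\Phi_s=\sum_ic_i\,\partial_{x_i}\Phi_s+B_s,\qquad B_s=\Phi_s^\circ\,u_m(m-s)\sum_iq_i(x_i-s).\tag{16}$$

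As a first application, take all $q_i=q_L$ and let $Q=\int e^{-\kappa s}\Phi_s\,ds$ with $\kappa$ small. By Eqs. (13) and (15), $Q\asymp e^{-\kappa b}$. For $s\ge m+L$ we have $|B_s|\lesssim\rho\Phi_s$. For $s=m+L-r$ with $r>0$, we have $N\bar u_L(m-s)\lesssim\rho e^{2r}$, while Eqs. (14) and (15) give $\Phi_s^\circ\lesssim e^{-4r}\Phi_{s'}$ for all $s'\in[m+L,m+L+1]$. Hence $\mathcal LQ\le(-\kappa c+C\rho)Q$, and the maximal inequality for supermartingales yields
$$\operatorname{Prob}\big(b_t<b_0+ct-C\rho t-r\ \text{for some }t\big)\lesssim e^{-\kappa r}.\tag{17}$$

---

We now bound the fluctuations. Define
$$\mathcal E=Y+(W-1)^2+\sum_A(n_A-z_A)^2,$$
$$\mathcal E_t^s=\mathcal E_t+\frac{|W_{t+s}-W_t|+\max_A|z_A(t+s)-z_A(t)|}{1+s}.$$
We claim that, uniformly in $s\ge0$ and in the integer $j\ge0$,
$$\langle Y_t\rangle\lesssim\frac1L+2^{-t/L^2},\qquad\frac1{L^2}\int_{jL^2}^{(j+1)L^2}\langle\mathcal E_t^s\rangle\,dt\lesssim\frac1L+2^{-j}.\tag{18}$$

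A star will mean that depths are measured from $b_0+2t$ instead of $b_t$. A primed sum runs over the families and also over the whole population. If $\partial_tf+\partial_d^2f=0$, then
$$d\sum_{i\in A}e^{-d_i^*}f(t,d_i^*)=-\rho\,\chi_AW^*f(t,d_m^*)\,dt+dM^A,\tag{19}$$
where $M^A$ is a martingale. In particular, $Y^*$ is a supermartingale.

Fix a small constant $\epsilon$, and let $\theta$ be the first time at which $Y^*\ge\epsilon$. Then $\operatorname{Prob}(\theta<\infty)\le Y_0/\epsilon$. If $|f|+|\partial_df|\le Ke^{d/4}$ for $d\ge0$, we have
$$\sum_A{}'\Big\langle\sup_{t\le\theta}M^A(t)^2\Big\rangle\lesssim K^2\Big\langle\int_0^\theta\sum_ie^{-3d_i^*/2}dt\Big\rangle\le4K^2Y_0.\tag{20}$$
The first inequality bounds the diffusive and jump variances, using the fact that the removed individual is the deepest. The second holds because $\sum_i(e^{-d_i^*}-e^{-3d_i^*/2})$ is nonnegative up to $\theta$ and has drift at most $-\frac14\sum_ie^{-3d_i^*/2}$.

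Introduce the modes
$$Z_k^A=\sum_{i\in A,\ d_i\le L}e^{-d_i}\frac{\sin k\omega d_i}\omega,\qquad V=\sum_A{}'\sum_{k\ge2}k^{-4}(Z_k^A)^2.$$
We omit $A$ for the whole population. Note that $Z_1^A=z_A$ and $|Z_k^A|\le kz_A$, so $V\lesssim1$.

Let $\mathcal G$ be the event that $\theta>3L^2$ and that, for the whole population, the martingale associated with $f=e^{\omega^2t}\omega^{-1}\sin\omega d$ stays within $\pm\epsilon$ up to time $3L^2$. By Eq. (20), $\mathcal G$ fails with probability $O(Y_0)$.

On $\mathcal G$ we have $Z_1^*\le2$ up to time $3L^2$. Indeed, removals at depth less than $L$ lower the corresponding sum in Eq. (19), and deeper ones change it at a rate $O(\rho)$. Hence $S(b_0+2t)\lesssim1$, and Eq. (14) gives $W^*\lesssim1$. Since $W^*\asymp e^{L-d_m^*}$, also $W^*|d_m^*-L|\lesssim1$. Thus Eq. (19) gives, on $\mathcal G$,
$$Z_k^{A*}(t)=e^{-k^2\omega^2t}Z_k^A(0)+M_k^A(t)+O(k/L),\qquad\sum_A{}'\langle M_k^A(t)^2;\mathcal G\rangle\lesssim k^2Y_0.\tag{21}$$
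Here and in the next equation, the $O(\cdot)$ terms remain of the stated size after their absolute values are summed over $A$.

In particular $Z_1^*\asymp1$. Lowering the level by a bounded amount $r$ turns $Z_k^{A*}$ into $e^r[Z_k^{A*}+O(kY_A^*)]$. For $\epsilon$ small, we therefore have on $\mathcal G$
$$Z_k^A(t)=\frac{Z_k^{A*}(t)}{Z_1^*(t)}+O(kY_t^*),\qquad W_t=\frac{W_t^*}{Z_1^*(t)}+O(Y_t^*),\qquad Y_t\asymp Y_t^*.\tag{22}$$

To bound $Y$, measure depths from $\beta+2t$, where $\beta\ge b_0$. Take for $f$ the odd, $2L$-periodic solution which equals 1 on $(0,L)$ at time $L^2$. Then $|f|\le1$, and on $[0,L]$ one has $f\ge0$ and $f(0,d)\lesssim\sin\omega d$. Individuals deeper than $L$ contribute $O(\rho)$ to the sum in Eq. (19), and their removal contributes $O(\rho L^2)$. Optional stopping gives
$$\Big\langle\sum_ie^{x_i(L^2)-\beta-2L^2};\ \text{no individual has reached the level}\Big\rangle\lesssim1/L.$$

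With $\beta=b_0$, this shows that $\langle Y_{L^2};\mathcal G\rangle\lesssim1/L$, and hence that $\langle Y_{L^2}\rangle\lesssim Y_0$. With $\beta=b_0+r$, the level is reached with probability $O(e^{-r})$, and Eq. (17) gives $\langle Y_{L^2}\rangle\lesssim e^{-\kappa r}+e^{2r}/L$. So $\langle Y_{L^2}\rangle=o(1)$ uniformly in the initial state. Restart at time $L^2$, using the first bound if $\mathcal G$ has not yet failed and the second bound otherwise. This gives
$$\langle Y_{2L^2}\rangle\le C/L+o(1)Y_0.$$
Equations (21) and (22) also give $\langle V_{L^2}\rangle\le8e^{-6\pi^2}V_0+CY_0$. Iterating these two inequalities, we find
$$\langle Y_t+V_t\rangle\lesssim1/L+2^{-t/L^2}.$$
To finish the proof of Eq. (18), it is now enough to bound the average of $\langle\mathcal E_t^s;\mathcal G\rangle$ over $L^2\le t\le2L^2$ by $C(Y_0+V_0)$.

On $\mathcal G$, the function $W^*$ is bounded, and Eq. (7) gives $W_{t+s}^*-W_t^*\ge-C(s/L^2+L^{-10})$. The integral of this increment over $t$ is $O(s)$, because it telescopes. As long as both times lie in $[0,3L^2]$, it follows that
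$$\int|W_{t+s}^*-W_t^*|\,dt\lesssim s+1/L.\tag{23}$$
The variances of the increments of the martingales $e^{\omega^2t}M_1^A$ over a time $s$ integrate to $O(sY_0)$. Also $\langle Y_t^*\rangle\le Y_0$ and $1/L\lesssim Y_0$. With Eqs. (21)–(23) and the Cauchy-Schwarz inequality, this bounds the increments in $\mathcal E_t^s$ as required for $s\le L^2$. For $s>L^2$ the bound is trivial.

It remains to relate the number of individuals in a family to its weight $z_A$. Let $\Gamma_u(x)=(4\pi u)^{-1/2}e^{-x^2/4u}$, and define
$$\Pi_u(d)=-2\sum_{j\in\mathbb Z}\Gamma_u'(L-d+2jL)=\rho\sum_{k\ge1}(-1)^{k+1}k\,e^{-k^2\omega^2u}\,\frac{\sin k\omega d}\omega.$$
Let $G$ be the continuous odd function which equals $e^{-x}$ for $x\ge L^{-3}$ and is linear on $[-L^{-3},L^{-3}]$, and let $G_u=\Gamma_u*G$. Put $\tau=L^{9/5}$. Let $y$ run over a grid of mesh $L^{-3}$ in $[L-C_1,L+C_1]$, where $C_1$ is a large constant. For $L^2\le t\le2L^2$, we use Eq. (19) on two successive intervals.

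On $[0,t-\tau]$ we take $f(s,d)=\Pi_{t-s}(d)/\rho$. Equation (20) applies with $K\lesssim1$, since $\Pi_u(0)=0$, $|\Pi_u'|\lesssim L^{-3}$ for $d\le L/2$, and $|\Pi_u|+|\Pi_u'|\lesssim1$ everywhere. The removal term is $O(\tau^{-1/2})$, since $|\Pi_u(d)|\lesssim|d-L|u^{-3/2}$.

On $[t-\tau,t]$ we take $f(s,d)=G_{t-s}(y-d)/\rho$. This function and its derivative are $O(L^6)$ everywhere, and are $O(e^{-\kappa L^{1/5}})$ for $d\le L/2$. Hence $K\lesssim L^{-10}$, and the martingale is negligible for all grid points at once.

At the junction, Taylor's formula and $\int_0^\infty xe^{-x}dx=1$ give $G_\tau=-2\Gamma_\tau'+O(\tau^{-2})$. Together with the Gaussian decay, this shows that $|G_\tau(y-d)-\Pi_\tau(d)|$ is $O(\tau^{-3/2}d/L)$ for $1\le d\le L-1$, and $O(1/\tau)$ beyond. The mismatch between the two sums is thus $O(L^{3/10}Y^\flat+1/\tau)$, where
$$Y^\flat=\sum_ie^{-d_i^*}\min(d_i^*/L,\,L-d_i^*)_+$$
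is evaluated at time $t-\tau$. To estimate $Y^\flat$, use Eq. (19) with the odd periodic solution whose final value on $[0,L]$ is $\min(d/L,L-d)$. This solution is concave on $[0,L]$ and lies between 0 and $d/L$, so $K\lesssim1/L$. The initial term and the removal term are $O(1/L)$. Hence $\langle(Y^\flat)^2;\mathcal G\rangle\lesssim L^{-2}$.

Collecting these estimates, we obtain at time $t$
$$\frac1\rho\sum_{i\in A}e^{-d_i^*}G(y-d_i^*)+\int_0^\tau\big[\chi_AW^*G_u(y-d_m^*)\big]_{t-u}du=e^{-\omega^2t}z_A(0)+\mathcal R_A(y),\tag{24}$$
where $\langle\max_y\sum_A'\mathcal R_A(y)^2;\mathcal G\rangle\lesssim Y_0+V_0$. Note that $|G_u(x)|\lesssim|x|/[\sqrt u\,(1+u)]$.

Suppose first that $d_m^*(t)>L+C_1-1$. Take the largest $y$, and take for $A$ the whole population. By Eq. (7), $d_m^*\ge y-2$ throughout $[t-\tau,t]$, so the left side of Eq. (24) is at most $Ce^{-C_1}$. For $C_1$ large, this forces $|\mathcal R|\ge e^{-2\pi^2}/2$. This case thus has probability $O(Y_0+V_0)$.

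Otherwise, choose $y$ with $L^{-3}\le y-d_m^*(t)\le2L^{-3}$. The first term of Eq. (24) is then $W_t^*n_A(1+O(L^{-3}))$. Since $W_{t-u}^*\lesssim W_t^*$, the second term, summed in absolute value over $A$, is at most
$$C\int_0^\tau\frac{|W_t^*-W_{t-u}^*|+L^{-3}}{\sqrt u\,(1+u)}\,du.$$
This quantity is bounded, and by Eq. (23) its average over $t$ is $O(\sqrt\tau/L^2)$, which is smaller than $1/L$.

Now divide Eq. (24) by $Z_1^*(t)$ and use Eqs. (21) and (22). The time average of $\langle\sum_A'(Wn_A-z_A)^2;\mathcal G\rangle$ is $O(Y_0+V_0)$. The term for the whole population is $(W-1)^2$, and the other terms then control $\sum_A(n_A-z_A)^2$. This completes the proof of Eq. (18).

---

We can now compute the genealogy. For a family $A$ and for $\xi,\xi'\in\{0,1\}$, define
$$F_A^{\xi\xi'}(a)=\int\Big[\mathbf 1_{s>0}-\prod_{i\in A}q_{L+\xi}(x_i+a-s)\prod_{i\notin A}q_{L+\xi'}(x_i-s)\Big]ds.\tag{25}$$
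This measures the position that the front would have if $A$ were displaced by $a$. It plays the role of the variable $X_g$ in the exponential model of [6]. Equation (16) remains valid with the displacement, and it gives
$$\mathcal LF=c_{L+\xi'}+(c_{L+\xi}-c_{L+\xi'})\,\partial_aF-\int B_s\,ds.\tag{26}$$
Let $D=1-z+ze^a$. For $j\ge1$, let $P_j(z)=\partial_a^j\ln D|_{a=0}$, a polynomial of degree $j$, and set
$$K_j=\sum_AP_j(z_A),\qquad J_j^{\xi\xi'}=\sum_A\partial_a^jF_A^{\xi\xi'}(0).$$
We claim that
$$J_j^{\xi\xi'}=K_j+O(Y),\tag{27}$$
and that, when Eq. (6) holds,
$$\frac{\mathcal LF-c}\rho\simeq\xi'+(\xi-\xi')\frac{ze^a}D-\frac{We^{a\chi}}D\Big[\ln\frac{We^{a\chi}}D+\xi'+(\xi-\xi')\chi\Big],\tag{28}$$
with $z=z_A$ and $\chi=\chi_A$. The sign $\simeq$ means equality up to $O(\mathcal E)$, both at $a=0$ and after applying $\sum_A\partial_a^j$ at $a=0$.

By Eq. (11), each term of a derivative in $a$ contains a factor bounded by $C\sum_{i\in A}\bar u_L(x_i-s)$ or by $\chi_A$. Powers of $S(s)$ can be absorbed into $E_s=\exp(-\kappa\int_s^\infty S)$, since $S(s+1)\gtrsim S(s)$. Thus Eq. (15) gives, at $a=0$,
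$$\sum_A|\partial_a^j\Phi_s|\lesssim\min(S,1)\,E_s,\qquad|B_s|+\sum_A|\partial_a^jB_s|\lesssim N\bar u_L(m-s)\,E_s.$$
By Eqs. (13) and (14), these bounds integrate to $O(1)$ and $O(\rho)$ respectively. We may therefore assume that $Y$ is small and, for Eq. (28), that $1/2\le W\le2$.

Put $s=b+r$, with $\frac12\ln Y\le r\le4\ln(1/Y)$. By Eq. (10), the functions $-\ln q_{L+\xi}(y)$ and their derivatives of any fixed order equal $e^y[-\omega^{-1}\sin\omega y+O(1)]$ for $-3L\le y\le0$. Deeper individuals are controlled by Eq. (11). Hence, for every $j\ge0$,
$$\sum_{i\in A}(-\ln q_{L+\xi})^{(j)}(x_i-s)=e^{-r}\Big[z_A+O\big((1+|r|)(Y_A+\rho n_A)\big)\Big],$$
and likewise for the complement of $A$. We may thus replace $\Phi_s$ and $\Phi_s^\circ$ by $\exp(-De^{-r})$, and $\sum_iq_i$ by $N$. Near the zero of the wave, Eqs. (1) and (10) give
$$Nu_{L+\xi}(m+a-s)=\rho We^{a-r}\Big[\ln W+a-r+\gamma_E+\xi+O\Big(\frac{1+|r|}L\Big)\Big],$$
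with the same accuracy for derivatives in $a$.

Every error term carries a factor $e^{-r}\exp(-e^{-r}/2)$ times a polynomial in $|r|$ and $e^{-r}$. After integration, the errors are $O(Y)$ for $J_j$ and $O(\rho Y)$ for $B_s$. The excluded values of $r$ contribute no more. For large $r$ this follows from the factor $e^{-r/2}$ in the bounds above, and for $r<\frac12\ln Y$ it follows from $S(b+r)\gtrsim Y^{-1/2}$. Finally,
$$\int e^{-r-De^{-r}}dr=\frac1D,\qquad\int(\gamma_E-r)\,e^{-r-De^{-r}}dr=-\frac{\ln D}D,$$
and $c_{L+1}-c=\rho(1+O(1/L))$. Equations (27) and (28) follow.

The velocity is an immediate consequence. Work in the steady state with a single family, $a=0$ and $\xi=\xi'$. The difference $F-m$ is stationary, and $F$ has bounded gradient, jumps and drift, so $v_N=\langle\mathcal LF\rangle$. Configurations which violate Eq. (6) are negligible, since $|\mathcal LF|\lesssim N$ always. By Eqs. (18) and (28),
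$$v_N=c+\rho\,\langle\xi(1-W)-W\ln W\rangle+O(\rho/L).$$
Comparing $\xi=0$ with $\xi=1$ gives $\langle W-1\rangle=O(1/L)$. Since $W\ln W=W-1+O(\mathcal E)$, we get $v_N=c+O(L^{-4})$, which is Eq. (4).

The same comparison works for the families. For $\lambda\ge0$ in a bounded range and a stopping time $\Theta\le\sigma$, write
$$[\![f]\!]=\Big\langle\int_0^\Theta e^{-\lambda\rho t}f_t\,dt\Big\rangle,\qquad\eta=L^2+\frac{[\![1]\!]}L+T\big\langle Y_0+e^{-\lambda\rho\Theta}Y_\Theta\big\rangle.$$
The weight $e^{-\lambda\rho t}\mathbf 1_{t<\Theta}$ is nonincreasing. On each window of length $L^2$, bound it by its value $\lceil\log_2L\rceil$ windows earlier, and apply Eq. (18) from that time. For the first windows, apply Eq. (18) from time 0. This gives $[\![\mathcal E^s]\!]\lesssim\eta$.

Next, $\mathcal Ln_A=n_A-\chi_A$. Hence $n_A(t)$ is the conditional expectation, given the past at time $t$, of $\int_0^\infty e^{-s}\chi_A(t+s)\,ds$. Insert this representation and shift time by $s$. Because $\sum_A\chi_A=1$, we obtain for every polynomial $\Psi$
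$$\Big|\Big[\!\!\Big[\sum_A(\chi_A-n_A)\Psi(W,z_A)\Big]\!\!\Big]\Big|\lesssim\int_0^\infty e^{-s}\big(s+(1+s)[\![\mathcal E^s]\!]\big)ds\lesssim\eta.\tag{29}$$
For a polynomial $\Psi(z)$, the Cauchy-Schwarz inequality and $\sum_A(n_A-z_A)=O(Y)$ give $(W-1)\sum_A(n_A-z_A)\Psi(z_A)=O(\mathcal E)$. By Eq. (29), any term $(W-1)\sum_A(\chi_A-z_A)\Psi(z_A)$ therefore contributes only $O(\eta)$ inside $[\![\cdot]\!]$.

Since $\chi$ takes only the values 0 and 1, the right side of Eq. (28) can be written as an affine function of $\chi$. Its value at $\chi=z$ is
$$(1-W)\big[\xi'+(\xi-\xi')\partial_a\ln D\big]-W\ln W-W\big[a\,\partial_a\ln D-\ln D\big].$$
At $W=1$, its slope is $-\xi'\partial_z\ln D$ plus a term which depends on $\xi$ and $\xi'$ only through $\xi-\xi'$. Expand this slope around $W=1$, and differentiate $j$ times in $a$. With suitable polynomials $\Psi_{j,\xi-\xi'}$, we get
$$\begin{aligned}T[\![\mathcal LJ_j^{\xi\xi'}]\!]={}&-(j-1)[\![WK_j]\!]+(\xi-\xi')[\![(1-W)K_{j+1}]\!]\\&-\Big[\!\!\Big[\sum_A(\chi_A-z_A)\big(\xi'P_j'+\Psi_{j,\xi-\xi'}\big)(z_A)\Big]\!\!\Big]+O(\eta).\end{aligned}\tag{30}$$
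On the other hand, by Dynkin's formula and Eq. (27), the left side equals
$$\lambda[\![K_j]\!]-T\big\langle K_j(0)-e^{-\lambda\rho\Theta}K_j(\Theta)\big\rangle+O(\eta),$$
whatever the values of $\xi$ and $\xi'$.

Subtract the case $(\xi,\xi')=(0,0)$ from the case $(1,1)$. As the $P_j'$ span all polynomials, this shows that $[\![\sum_A(\chi_A-z_A)\Psi(z_A)]\!]=O(\eta)$ for every polynomial $\Psi$. Subtracting the case $(0,0)$ from the case $(1,0)$ then shows that $[\![(1-W)K_j]\!]=O(\eta)$ for $j\ge2$. All the terms linear in the fluctuations have now been bounded, and Eq. (30) reduces to
$$(j-1+\lambda)[\![K_j]\!]=T\big\langle K_j(0)-e^{-\lambda\rho\Theta}K_j(\Theta)\big\rangle+O(\eta).\tag{31}$$
The same cancellation, combined with Eq. (29) and a Taylor expansion of $n_A^p$ around $z_A$, gives
$$\Big[\!\!\Big[\sum_An_A^p\Big]\!\!\Big]=\Big[\!\!\Big[\sum_Az_A^p\Big]\!\!\Big]+O(\eta)=\sum_{j=1}^pe_{pj}[\![K_j]\!]+O(\eta).\tag{32}$$
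The coefficients are defined by $z^p=\sum_je_{pj}P_j(z)$. To find them, substitute $a=\ln(1+x)$ in $\ln D$ and in $e^{wa}-1$, and compare the coefficients of $x^p$. This gives
$$\sum_je_{pj}w^{j-1}=\prod_{i=1}^{p-1}(1-w/i).$$

Now start in the steady state, with each individual forming its own family. Then $\operatorname{Prob}(T_p\le t)=\langle\sum_An_A(t)^p\rangle+O(1/N)$. Stationarity and Eq. (18) give $\langle Y_0\rangle\lesssim1/L$. Also $K_j(0)=1+O(Y_0)$, because $P_j(z)=z+O(z^2)$ and $\zeta(d)^2\lesssim e^{-d}$.

Take $\lambda>0$ and $\Theta=\sigma$, which equals $L^{10}$ with overwhelming probability. Then $\eta\lesssim L^2$, and Eqs. (31) and (32) give
$$\langle e^{-\lambda T_p/T}\rangle=\sum_je_{pj}\frac\lambda{j-1+\lambda}+O(1/L).$$
This is Eq. (2).

---

To obtain the mean, we must take $\lambda=0$, and this requires showing that the losing families disappear quickly.

We first improve Eq. (7) over long times. For $r$ larger than some constant,
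$$\operatorname{Prob}\big(m_t<m_0+ct-r(1+\rho t)\ \text{for some }t\big)\lesssim e^{-\kappa r}.\tag{33}$$
Indeed, $b_0\ge m_0+L-C$, while $m\ge b-L-C$ whenever $W\ge1/2$. By Eq. (17), except with probability $O(e^{-\kappa r})$, we have $m_t\ge m_0+ct-\frac r2(1+\rho t)$ at all times at which $W\ge1/2$. By Eq. (7), the event in Eq. (33) then requires, for some $j$, that $W<1/2$ throughout at least $\kappa r(1+j/L)$ consecutive windows of length $L^2$, beginning with the $j$-th. Equation (18), restarted every fixed number of windows, bounds the probability of this by
$$C\sum_j(1/L+2^{-j})\,e^{-\kappa r(1+j/L)}\lesssim e^{-\kappa r}.$$

Say that the population has *gap* $g$ if $W\ge1/2$ and the complement $\bar A$ of some family satisfies $z_{\bar A}+Y_{\bar A}\le e^{-g}$. Suppose that this holds at time 0, with $g_0\le g\le\ln^2L$ and $g_0$ a large constant. Put $\Delta_t=g(1+\rho t)/10$. We claim that, except with probability $O(e^{-\kappa g})$, at all later times
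$$z_{\bar A}+Y_{\bar A}\lesssim e^{-\Delta_t/2},\qquad n_{\bar A}\lesssim L^3e^{-\Delta_t}.\tag{34}$$
In particular, $\bar A$ is then extinct by time $L^4$.

To see this, let $\ell=L-g/4$ and $s_t=b_0-g/2+c_\ell t$, and note that $c_\ell\le c-\rho g/5$. As long as the event of Eq. (33) with $r=g/10$ has not occurred,
$$m_t-s_t\ge-\ell+\Delta_t,\qquad b_t-s_t\ge g/4+\Delta_t.$$
All individuals then lie where $u_\ell(x-s_t)\asymp\bar u_\ell(x-s_t)$. Equation (16), with $q_i=1$ outside $\bar A$, shows that $1-\prod_{i\in\bar A}q_\ell(x_i-s_t)$ is a nonnegative supermartingale during that time. Its initial value is at most $Ce^{g/2}(z_{\bar A}+gY_{\bar A})\lesssim e^{-g/3}$.

Except with probability $O(e^{-g/3})$, this supermartingale stays below a small constant. Then all of $\bar A$ stays below $s_t$, and $\sum_{i\in\bar A}\bar u_\ell(x_i-s_t)\lesssim1$. Each term of this sum is at least $e^{\Delta_t-L}$, which gives the bound on $n_{\bar A}$. Comparing $\zeta$ with $\bar u_\ell$ gives $z_{\bar A}+Y_{\bar A}\lesssim(1+b_t-s_t)e^{-(b_t-s_t)}$, which completes the proof of Eq. (34).

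Now start from any configuration and any families, and wait a time $L^2$, so that Eqs. (6) and (7) apply. Use Eq. (31) with $j=2$, $\Theta=\sigma$ and a small constant $\lambda$. It gives $[\![K_2+\mathcal E]\!]\le CT$, with $C$ independent of $\lambda$ for large $N$, while $[\![1]\!]\sim T/\lambda$. When $Y$ is small, $1-\max_Az_A\le K_2$. Hence the gap $g_0$ is reached within a time $O(T)$ with probability at least $1/2$.

By Eqs. (34) and (18), a gap $g$ becomes a gap $2g$ within a further time $41T$, except with probability $O(e^{-\kappa g}+1/L)$. It takes $O(\ln\ln L)$ doublings to reach the gap $\ln^2L$, and their failure probabilities add up to less than $1/2$. After a failure we start again.

The first time $\theta_*$ at which the gap is $\ln^2L$ therefore has an exponential tail, and $\langle\theta_*\rangle\lesssim T\ln\ln L$. In the same way, the time at which a single family remains has second moment $O(L^8)$.

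Return to the steady state with one family per individual, and take $\lambda=0$ and $\Theta=\min(\theta_*+T,\sigma)$. Equation (18), restarted at $\theta_*$, gives $\langle Y_\Theta\rangle\lesssim1/L$, so that $\eta\lesssim L^2\ln\ln L$. For $j\ge2$ we have $|P_j(z)|\lesssim z(1-z)$, so Eq. (34) gives $\langle|K_j(\Theta)|\rangle\lesssim1/L$.

The mean of $\int_\Theta^\infty(1-\sum_An_A^p)\,dt$ is $o(1)$. This follows from Eq. (34) when it holds, and otherwise from the Cauchy-Schwarz inequality, because the exceptional event has probability $O(e^{-\kappa\ln^2L})$. Sampling without replacement changes the integrand by $O(1/N)$, and only until a single family remains. Since $e_{p1}=1$ and $K_1=1+O(Y)$, Eqs. (31) and (32) give
$$\langle T_p\rangle=\Big[\!\!\Big[1-\sum_An_A^p\Big]\!\!\Big]+o(1)=-T\sum_{j=2}^p\frac{e_{pj}}{j-1}+O(\eta)=t_pT+O(L^2\ln\ln L).$$
This proves Eq. (3), and with it Eq. (5).

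---

The effective length introduced in [5] for the motion of the front thus also sets the clock of the genealogy beyond the leading order. The correction of relative size $\ln\ln N/\ln N$ is the same for all $p$, so it cancels in the ratios $\langle T_p\rangle/\langle T_2\rangle$. It does affect the apparent exponent. By Eq. (5), the exponent obtained by comparing the sizes $N$ and $N^2$ is
$$\log_2\frac{\langle T_2\rangle_{N^2}}{\langle T_2\rangle_N}=3-\Big(\frac9{2\ln2}+o(1)\Big)\frac{\ln\ln N}{\ln N}.$$
It approaches 3 slowly and from below. This is the direction of the discrepancy reported in [6], although an asymptotic formula cannot account quantitatively for the sizes simulated there.

Several questions remain open. The factor $\ln\ln L$ in Eq. (3) comes only from the number of doublings of the gap, and we expect that it can be removed. We have not treated the diffusion constant at this order. Finally, the proof uses the continuity of the paths and the fact that selection acts at a single point, so it does not cover the discrete-time models A and B of [6].

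---

[1] R. A. Fisher, Annals of Eugenics **7**, 355 (1937); A. Kolmogorov, I. Petrovsky, and N. Piscounov, Bull. Univ. État Moscou A **1**, 1 (1937).

[2] É. Brunet and B. Derrida, Phys. Rev. E **56**, 2597 (1997).

[3] J. Bérard and J.-B. Gouéré, Commun. Math. Phys. **298**, 323 (2010).

[4] C. Mueller, L. Mytnik, and J. Quastel, Invent. Math. **184**, 405 (2011).

[5] É. Brunet, B. Derrida, A. H. Mueller, and S. Munier, Phys. Rev. E **73**, 056126 (2006).

[6] É. Brunet, B. Derrida, A. H. Mueller, and S. Munier, Europhys. Lett. **76**, 1 (2006), arXiv:cond-mat/0603160.

[7] E. Bolthausen and A.-S. Sznitman, Commun. Math. Phys. **197**, 247 (1998).

[8] É. Brunet, B. Derrida, A. H. Mueller, and S. Munier, Phys. Rev. E **76**, 041104 (2007), arXiv:0704.3389.

[9] J. Berestycki, N. Berestycki, and J. Schweinsberg, Ann. Probab. **41**, 527 (2013), arXiv:1001.2337.

[10] P. Maillard, Probab. Theory Relat. Fields **166**, 1061 (2016), arXiv:1304.0562.

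[11] J. Berestycki and O. Tough, *Selection principle for the N-BBM*, arXiv:2407.05792.

[12] H. P. McKean, Comm. Pure Appl. Math. **28**, 323 (1975); J. Neveu, in *Seminar on Stochastic Processes 1987* (Birkhäuser, 1988).

[13] J. W. Harris, S. C. Harris, and A. E. Kyprianou, Ann. Inst. H. Poincaré Probab. Stat. **42**, 125 (2006); J. Berestycki, N. Berestycki, and J. Schweinsberg, J. Stat. Phys. **143**, 833 (2011).
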